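\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\makeatletter\let\c@equation\c@thm\makeatother
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cW}{\mathcal W}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\g}{\mathfrak g}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\fZ}{\mathfrak Z}
\newcommand{\bi}{\mathbf i}
\newcommand{\sM}{\mathsf M}
\newcommand{\cI}{\operatorname{c-Ind}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
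\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}

\title{On the Breuil--Schneider conjecture:\\ Locally algebraic vectors in the general case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $p\nmid 2n$. We compute the locally algebraic vectors in every Banach space representation $V(r)$ of $GL_n(F)$ given by the patching construction of Caraiani, Emerton, Gee, Geraghty, Pa\v{s}k\={u}nas and Shin. If $r$ is de Rham of regular weight they form exactly the Breuil--Schneider representation $BS(r)$. This includes the non-generic case, where $BS(r)$ is reducible.
\end{abstract}

\tableofcontents

\section{Introduction}

Patching attaches to a local Galois representation $r$ an admissible unitary Banach space representation $V(r)$ of $GL_n(F)$, which is a candidate for the $p$-adic local Langlands correspondence \cite{CEG}. Its locally algebraic vectors ought to be the representation $BS(r)$ of Breuil and Schneider \cite{BS}. Pyvovarov \cite{Pyv} proved this when $r$ is generic and lies on an automorphic component. Theorem \ref{main} removes both hypotheses. Most of the paper is devoted to the first one.

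\subsection{Notation}

We assume $p\nmid 2n$, as in the construction of $V(r)$. Let $F/\Q_p$ have degree $d$ and uniformizer $\varpi$, and put $G=GL_n(F)$, $K=GL_n(\cO_F)$. The coefficient field $E/\Q_p$ is finite, with ring of integers $\cO$. We enlarge it when necessary, so that any given closed point is rational. Our conventions are those of \cite[\S1.8]{CEG}: the cyclotomic character $\varepsilon$ has Hodge--Tate weight $-1$, and the parameter of a smooth representation $\pi$ is $\mathrm{rec}_p(\pi\otimes|\det|^{(1-n)/2})$. We use the same twist for the factors of a Levi subgroup. The functors $i_P$ and $r_P$ are normalized, and $W_\xi$ is the algebraic representation of highest weight $\xi$.

\subsection{The Breuil--Schneider conjecture}

Let $r:G_F\to GL_n(E)$ be de Rham of regular weight, with Hodge--Tate weights $i_{\kappa,1}<\dots<i_{\kappa,n}$ for $\kappa:F\hookrightarrow E$. Put $\xi_{\kappa,j}=-i_{\kappa,j}+j-1$ and $\pi_{alg}(r)=W_\xi$. Let $\pi_{sm}(r)$ be the irreducible representation with parameter $WD(r)^{F-ss}$, and let $\pi_{gen}(r)$ be the standard module of which it is the Langlands quotient. Then
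\[BS(r)=\pi_{gen}(r)\otimes\pi_{alg}(r).\]
The socle of $\pi_{gen}(r)$ is irreducible and is its only generic constituent (\cite{JS}, \cite[\S4.3]{EH}). One calls $r$ generic if $\pi_{gen}(r)=\pi_{sm}(r)$, that is, if no two of its segments are linked.

The conjecture asserts that $BS(r)$ has a $G$-invariant norm; the converse assertion is a theorem of Hu \cite{Hu}. The isomorphism $V(r)^{l.alg}\simeq BS(r)$ is a stronger statement. For generic $r$ on an automorphic component it is \cite[Theorem 4.35]{CEG} in the potentially crystalline case and \cite[Theorem 7.7]{Pyv} in general. For $GL_2(\Q_p)$ one can use the $p$-adic correspondence, see \cite{CEG2,Tun}. For non-generic $r$ in higher rank the closest result is \cite{Pyv2}, where an injection $BS(r)\to V(r)$ is obtained for crystalline $r$ under a generic Fontaine--Laffaille hypothesis.

\subsection{Typical representations}

An inertial type $\tau$ determines a Bernstein component $\Omega$, with centre $\fZ$ and Bushnell--Kutzko type $(J,\lambda)$. We use the summands $\sigma_{min}(\lambda)$ and $\sigma_{max}(\lambda)$ of $\mathrm{Ind}_J^K\lambda$, for which we refer to \cite{Pyv}. Their compact inductions to $G$ have endomorphism ring $\fZ$. An irreducible object of $\Omega$ contains $\sigma_{min}(\lambda)$ if and only if it is generic, and then it does so once.

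\subsection{Main result}

Fix a residual representation $\overline r$ with lifting ring $R^\square$. Let $M_\infty$ be a patched module of \cite[\S2]{CEG}, over the $R^\square$-algebra $R_\infty$. A point $x:R_\infty\to\cO$ gives a lift $r_x$ and the representation
\[V(r_x)=\Hom^{cont}_\cO(M_\infty\otimes_{R_\infty,x}\cO,E).\]

\begin{thm}\label{main}
Let $x:R_\infty\to\cO$ be any point. If $r_x$ is de Rham of regular weight, then
\[V(r_x)^{l.alg}\simeq\pi_{gen}(r_x)\otimes\pi_{alg}(r_x).\]
Otherwise $V(r_x)^{l.alg}=0$.
\end{thm}

\begin{coro}\label{norm}
If $r$ is de Rham of regular weight, then $BS(r)$ is the space of all locally algebraic vectors of an admissible unitary Banach space representation of $G$. In particular it has an invariant norm.
\end{coro}

Let $R^\square(\tau,\xi)$ be the potentially semi-stable lifting ring of type $\tau$ and weight $\xi$. In the notation of \cite{Pyv}, put
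\[R=R_\infty\otimes_{R^\square}R^\square(\tau,\xi)[1/p],\qquad \cW=M_\infty(\sigma_{min}^\circ)[1/p].\]
The automorphic components are those in the support of $\cW$. By \cite[Proposition 5.5]{Pyv}, $\cW$ is invertible on the regular locus of its support. We prove:

\begin{thm}\label{line}
The module $\cW$ is locally free of rank one on all of $\Spec R$.
\end{thm}

At a non-generic point several components of $\Spec R$ meet, and the Cohen--Macaulay property does not say how $\cW$ is glued along them. We combine three arguments.

First, $\cW$ is self-dual, which reduces its freeness to a short list of singularities in codimension at most two. The use of self-duality to identify a patched module is due to Manning \cite{Man1,Man2}. Second, these singularities become smooth when the weight varies. Here we adapt to non-generic points the method of Breuil--Hellmann--Schraen \cite{BHS} and Breuil--Ding \cite{BD}. Third, the Jacquet modules of $V(r_x)^{l.alg}$ turn out to be dual to the fibres of coherent Springer sheaves. These were introduced in \cite{BCHN,Hel,Zhu}, and Hellmann \cite{Hel} predicted their relation with the Emerton--Helm family \cite{EH}. That they are concentrated in one degree has been shown by other methods by Propp and by Zhu. We also need generators and a sharp bound on the fibres, and we deduce these from a theorem of Bezrukavnikov and Riche \cite{BR}.

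Automorphy of all components then follows from a connectedness statement on the Fargues--Fontaine curve and the method of Khare and Wintenberger. For earlier results on potential diagonalizability see \cite{BLGGT,BLL}.

\subsection{Outline of the paper}

Section \ref{s2} collects known facts. Section \ref{s3} is local and treats the Springer sheaves. Self-duality is proved in section \ref{s4}, and the weight is varied in section \ref{s5}. Sections \ref{s6} and \ref{s7} prove the two theorems on the support of $\cW$. Section \ref{s8} shows that this support is everything.

\section{Locally algebraic vectors. First properties}\label{s2}

Fix $\tau$ and $\xi$. For a smooth representation $\pi$ put
\[\cM(\pi)=M_\infty\otimes_{\cO[[G]]}(\pi\otimes W_\xi),\qquad \cO[[G]]=\cO[G]\otimes_{\cO[K]}\cO[[K]].\]
Then $\cW=\cM(\cI_K^G\sigma_{min}(\lambda))$, and the dual of the fibre of $\cM(\pi)$ at $x$ is $\Hom_G(\pi\otimes W_\xi,V(r_x))$. The following facts hold for every $\tau$ and $\xi$.

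\begin{itemize}
\item[(P1)] $R_\infty$ is an algebra over a power series ring $S_\infty$, and $M_\infty$ is finitely generated projective over $S_\infty[[K]]$. Put $e=\dim S_\infty[1/p]$. At closed points $R_\infty[1/p]$ is formally smooth over $R^\square[1/p]$ of relative dimension $e-n^2-dn(n-1)/2$. The ring $R$ is equidimensional of dimension $e$ \cite[\S2]{CEG}.
\item[(P2)] If $\pi$ is finitely generated projective in $\Omega$, then $\cM(\pi)$ is a maximal Cohen--Macaulay $R$-module or zero. The centre $\fZ$ acts through the map $\fZ\to R$ interpolating the local Langlands correspondence. For $\pi=\cI_K^G\sigma_{max}(\lambda)$, the ring $R$ acts through its potentially crystalline quotient, which is regular \cite[\S\S3, 5]{Pyv}.
\item[(P3)] $V(r_x)^{l.alg}=0$ unless $r_x$ is de Rham of regular weight. For $x\in\Spec R$ it equals $\pi_x\otimes W_\xi$, with $\pi_x$ admissible in $\Omega$ \cite[Proposition 4.33]{CEG}.
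\item[(P4)] If $r_x$ is generic and $x\in\operatorname{Supp}\cW$, then $\pi_x\simeq\pi_{sm}(r_x)$ \cite[Theorem 7.7]{Pyv}.
\end{itemize}

Let $x$ be a closed point of $\Spec R$ and $\omega=WD(r_x)$. Label the distinct irreducible constituents of the underlying Weil representation as $\eta_a$, with $a$ in a finite subset of $\Z$, so that $\eta_b\simeq\eta_a|\cdot|$ if and only if $b=a+1$. The segments of $\pi_{gen}(r_x)$ become intervals $[a,b]$.

An \emph{ordering} is a word $\bi=(i_1,\dots,i_k)$ in which $a$ occurs as often as $\eta_a$ occurs in $\omega$. It determines a standard parabolic $P$ with Levi $M$, and a supercuspidal representation $\rho_\bi$ of $M$ with parameter $(\eta_{i_j})_j$. Write $m_\bi(\pi)$ for the multiplicity of $\rho_\bi$ in $r_P(\pi)$. Let $s(\bi)$ be the number of ways to write $\bi$ as a shuffle of the segments, each read in decreasing order. By the geometric lemma,
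\begin{equation}\label{shuffle}
m_\bi(\pi_{gen}(r_x))=s(\bi).
\end{equation}

Let $(J_M,\lambda_M)$ be a product of maximal simple types contained in $\rho_\bi$. Put $\Lambda=\End_M(\cI_{J_M}^M\lambda_M)$ and $P_\bi=i_{\overline P}(\cI_{J_M}^M\lambda_M)$. The latter is finitely generated projective, and $\Lambda$ is finite flat over $\fZ$. The completion of $\Lambda$ at $\rho_\bi$ is $\widehat\Lambda=E[[z_{a,l}]]$, where the $l$-th occurrence of $\eta_a$ is twisted by the unramified character $\varpi\mapsto\exp z_{a,l}$. We identify these completions for all $\bi$. Let $\sM_\bi$ be the completion of $\cM(P_\bi)$ at $(x,\rho_\bi)$. Second adjointness gives
\begin{equation}\label{fibre}
\dim_E\sM_\bi/\mathfrak m_x\sM_\bi=m_\bi(\pi_x).
\end{equation}

Let $\bi_0$ be the decreasing ordering. The fibre $i_{\overline P}(\rho_{\bi_0})$ of $P_{\bi_0}$ is dual to a standard module, so its cosocle is irreducible and generic. Every ordering is reached from $\bi_0$ by \emph{moves} $\bi\to\bi'$, which replace consecutive letters $b,a$ with $b>a$ by $a,b$. A move is \emph{linked} if $b=a+1$. We then write $z$ for the difference of the variables attached to the two letters.

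\begin{lemma}\label{inter}
For each move there are maps $\alpha:P_\bi\to P_{\bi'}$ and $\alpha':P_{\bi'}\to P_\bi$, defined over $\widehat\Lambda$. They are isomorphisms if the move is not linked, and $\alpha\alpha'=z$ if it is.
\end{lemma}
\begin{proof}
The two supercuspidals are not isomorphic, so the standard intertwining operators are regular. Their composite is the inverse of the Plancherel measure. This has a simple zero in the linked case and is a unit otherwise \cite{Sha}.
\end{proof}

\section{Local deformation rings}\label{s3}

\subsection{The local model}

Let $U=\bigoplus_aU_a$, where $\dim U_a$ is the multiplicity of $\eta_a$. Put $H=\prod GL(U_a)$, $\g_j=\bigoplus_a\Hom(U_a,U_{a+j})$ and
\[\cL=\{(X,N)\in\g_0\times\g_1:[X,N]=0\}.\]
We can write $\omega=\bigoplus\eta_a\otimes U_a$, where $U_a$ is unramified with Frobenius $\exp X$, the operator $X$ is nilpotent, and the monodromy is $N$. So $\omega$ gives a point of $\cL$. The segments are the indecomposable summands of the quiver representation $(U,N)$. The normal space to the orbit of $N$ is $\Ext^1((U,N),(U,N))$. The space $\Ext^1([a,b],[a',b'])$ is a line if $a<a'\le b+1\le b'$ and vanishes otherwise. Thus each linked pair contributes one dimension.

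\begin{lemma}\label{model}
\begin{enumerate}
\item $\cL$ is a reduced complete intersection.
\item Some power series ring $R^+$ over $\widehat R_x$ is formally smooth over the completion of $\cL\times\prod_\kappa\mathrm{Flag}(\omega)$, where the flags are the Hodge filtrations. The ring $\widehat\fZ$ is identified with the completion of $E[\g_0]^H$.
\item If no pair of segments is linked, $\widehat R_x$ is regular. If exactly one pair is linked, $R^+\simeq E[[u,v,\dots]]/(uv)$.
\end{enumerate}
\end{lemma}
\begin{proof}
There are finitely many $H$-orbits in $\g_1$, and over each of them $\cL$ is a vector bundle of total dimension $\dim\g_0$. So $\cL$ is a complete intersection. For given $N$, a general $X$ acts by distinct scalars on the segments of some decomposition. It then acts invertibly on $\Ext^1$, so $\cL$ is smooth at $(X,N)$. This proves (1).

By \cite[Theorem 2.7.6]{Kis}, potentially semi-stable deformations of $r_x$ over artinian $E$-algebras are given by deformations of $\omega$ and of the Hodge flags, up to the choice of bases. Admissibility is automatic, as it is stable under extensions. The decomposition of $\omega$ above deforms uniquely. By (1) the resulting ring is reduced, and (2) follows from (P1).

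In the first case of (3) the orbit of $N$ is open. In the second it is a smooth divisor $v=0$, and the stabilizer of $N$ acts non-trivially on the normal line. So $\g_0$ surjects onto the logarithmic tangent bundle near $N$. The equations of $\cL$ are therefore $f_1=\dots=f_m=uv=0$, where $f_1,\dots,f_m,u,v$ are part of a system of coordinates.
\end{proof}

\subsection{The rings attached to orderings}

Let $\mathcal B$ be the flag variety of $H$. Given $\bi$, a point of $\mathcal B$ is the same as a graded complete flag in $U$ whose $j$-th graded piece has degree $i_j$. Let $Y_\bi\subset\mathcal B\times\g_1$ be the vector bundle over $\mathcal B$ where $N$ preserves this flag. Put
\[A=E[\cL]\otimes_{E[\g_0]^H}E[z_{a,l}].\]
It is finite flat and generically \'etale over $E[\cL]$, hence reduced. Let $A_\bi$ be the reduced quotient of $A$ defined by the following closed condition: some flag of type $\bi$ is stable under $X$ and $N$, and $X$ acts on its graded pieces by the corresponding $z_{a,l}$. A move which is not linked changes neither $Y_\bi$ nor $A_\bi$. A linked move replaces $Y_\bi$ by a divisor.

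\begin{thm}\label{springer}
\begin{enumerate}
\item $A_\bi$ is a maximal Cohen--Macaulay module over $E[\cL]$.
\item Its fibre at $(X,N)$ has dimension at most $s(\bi)$.
\item Let $\bi\to\bi'$ be a linked move and $I=\ker(A_\bi\to A_{\bi'})$. Then $z$ is not a zero divisor in $A_{\bi'}$, and $\mathrm{Ann}_{A_\bi}(I)=zA_\bi$.
\end{enumerate}
\end{thm}

If a group with Lie algebra $\mathfrak h$ acts on a smooth variety $Y$, let $\mathcal K(Y)$ be the Koszul complex on $\mathfrak h\times Y$ of the vector field given by the action. It has $E[\mathfrak h]\otimes\Omega_Y^j$ in degree $-j$. It is the structure sheaf of the derived zero locus, and its restriction to $0\in\mathfrak h$ is $\bigoplus_j\Omega^j_Y[j]$.

\begin{lemma}\label{hodge}
We have $H^q(Y_\bi,\Omega^j)=0$ for $q>j$. The $E[\g_1]$-module $H^j(Y_\bi,\Omega^j)$ is generated by the image of $H^j(\mathcal B,\Omega^j)$.
\end{lemma}
\begin{proof}
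Let $\cF$ be the flag variety of $GL(U)$ and $T\subset H$ a maximal torus. For an equivariant projective morphism $f:Z\to\cF\times\cF$ with $Z$ smooth, consider the property
\begin{itemize}
\item[$(*)$] $R^qf_*\Omega^j_Z=0$ for $q>j$, and $T$ acts trivially on the fibres of $R^jf_*\Omega_Z^j$ at the $T$-fixed points.
\end{itemize}

\emph{Galleries.} Let $\widetilde\g\subset\mathfrak{gl}(U)\times\cF$ be the Grothendieck resolution, and $\widetilde\g_s$ its parabolic version for a simple reflection $s$. Let $Z_w\subset\widetilde\g\times\widetilde\g$ be the closure of the graph of $w$ on the regular semisimple locus. By \cite[Theorem 2.2.1]{BR}, the convolution of the sheaves $\cO_{Z_s}$ along a reduced word for $w$ is $\cO_{Z_w}$. Let $\mathcal R_s$ be the structure sheaf of $\widetilde\g\times_{\widetilde\g_s}\widetilde\g=Z_1\cup Z_s$. The simple root cuts out $Z_1\cap Z_s$ in $Z_1$, so there is an equivariant exact sequence
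\[0\to\cO_{Z_1}\to\mathcal R_s\to\cO_{Z_s}\to0.\]
Also $\cO_{Z_s}*\mathcal R_s=\mathcal R_s$, since $Z_s\to\widetilde\g$ is a proper birational map of smooth varieties. Hence for $ws>w$ the object $\cO_{Z_w}*\mathcal R_s=\cO_{Z_{ws}}*\mathcal R_s$ is an extension of $\cO_{Z_{ws}}$ by $\cO_{Z_w}$. By induction every $\mathcal R_{s_1}*\dots*\mathcal R_{s_l}$ is a sheaf with an equivariant filtration by sheaves $\cO_{Z_w}$.

Let $Z$ be the variety of galleries of type $(s_1,\dots,s_l)$, and let $f$ record the two ends. Derived zero loci commute with fibre products along smooth maps. So $Rf_*\mathcal K(Z)$ is this convolution, viewed on $\mathfrak{gl}(U)\times\cF\times\cF$. Restrict it to $0\in\mathfrak{gl}(U)$. We find that $\bigoplus_jRf_*\Omega^j[j]$ lies in degrees $\le0$, and that its $H^0$ is filtered by equivariant quotients of $\cO_{\cF\times\cF}$. This proves $(*)$ for $Z$.

\emph{Chains.} We use Zelevinsky's embedding \cite{Zel}. Consider chains $C^0,\dots,C^k$ of increasing filtrations of $U$ with
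\[C^{j-1}_a\subset C^j_a,\qquad \dim C^j_a=\dim U_{<a}+\#\{l\le j:i_l=a\}.\]
Let $Z'$ be the variety of such chains together with complete flags refining $C^0$ and $C^k$. It is an iterated bundle of flag varieties. Two consecutive filtrations have a common refinement, and two refinements of $C^j$ are joined by a gallery of fixed type. So a variety of galleries admits a surjection $g:Z\to Z'$ over $\cF\times\cF$. The sheaf $\Omega^j_{Z'}$ is a direct summand of $Rg_*\Omega^j_Z$: a retraction is given by cup product with a power of an ample class, followed by the trace. Hence $Z'$ satisfies $(*)$.

Fix $C^k_a=U_{\le a}$ and impose the open conditions $C^0_a\cap U_{\ge a}=0$. Then $C^0_a=(1-N)U_{<a}$ for a unique $N\in\g_1$. The quotient $C^k/C^0$ is the representation $(U,N)$, and the chain is a stable flag of type $\bi$ in it. So over a $T$-stable affine neighbourhood of a fixed point with $N=0$, the variety $Z'$ is equivariantly the product of $Y_\bi$ with an affine space. The K\"unneth formula gives the vanishing. It also shows that $T$ acts trivially on the fibre of $H^j(Y_\bi,\Omega^j)$ at $N=0$. A central cocharacter of $H$ scales $N$, and its invariants in $H^j(Y_\bi,\Omega^j)$ are $H^j(\mathcal B,\Omega^j)$. The graded Nakayama lemma concludes the proof.
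\end{proof}

\begin{proof}[Proof of Theorem \ref{springer}]
\textbf{(1)}. Put $\mathcal S=R\Gamma(\mathcal K(Y_\bi))$ for the action of $H$. This is a complex over $E[\g_0\times\g_1]$ with finite cohomology supported on $\cL$. Grade it by giving degree one to $\g_0^*$ and to $1$-forms. By Lemma \ref{hodge} and Nakayama's lemma, $\mathcal S$ lies in cohomological degrees $\le0$, and $H^0(\mathcal S)/\g_0^*H^0(\mathcal S)=\bigoplus_jH^j(Y_\bi,\Omega^j)$. We have $H^0(\mathcal K(\g_1))=E[\cL]$ and $R\Gamma(\mathcal K(\mathcal B))=E[\g_0]\otimes_{E[\g_0]^H}E[z_{a,l}]$. So pullback defines a ring map $A\to H^0(\mathcal S)$, which is surjective by the lemma.

Let $\mathbb D=R\Hom(-,E[\g_0]\otimes\Omega^{top}_{\g_1})[\dim\g_1]$, with the target in grading degree zero at its generator. The wedge product and Grothendieck duality give a graded $H$-equivariant isomorphism
\begin{equation}\label{dual}
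\mathbb D\mathcal S\simeq\mathcal S(\dim Y_\bi).
\end{equation}
As $\cL$ has codimension $\dim\g_1$, the left side lies in degrees $\ge0$. So $\mathcal S$ is a module, and it is maximal Cohen--Macaulay. It is thus a quotient of $A$ whose associated primes are minimal in $A$, so it is reduced. Its support is the image of the zero locus of the vector field. Hence $\mathcal S=A_\bi$.

\textbf{(2)}. By scaling and semicontinuity we may take $X=0$. Let $\mathbb G_m$ act on the segments by distinct weights which increase with their left end points. It fixes $N$ and has positive weights on $\Ext^1$. So it contracts to $N$ an affine slice $S\subset\g_1$ transverse to the orbit. Let $Y$ be the preimage of $S$ in $Y_\bi$. It is smooth, and \'etale locally at $N$ the map $Y_\bi\to\g_1$ is the product of $Y\to S$ with an affine space. By the K\"unneth formula and Lemma \ref{hodge}, our fibre is the fibre of $\bigoplus_jH^j(Y,\Omega^j)$ at $N$. It is spanned by classes from $\mathcal B$, which are invariant. It therefore suffices to bound $\bigoplus_jH^j(Y,\Omega^j)^{\mathbb G_m}$.

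The fixed points of $Y$ are the $s(\bi)$ shuffles, and their attracting cells filter $Y$. Let $C$ be such a cell, and $T^+\oplus T^-$ the tangent space at its fixed point, split by the sign of the weights. The local cohomology of $\bigoplus_j\Omega^j$ along $C$ has the same character as
\[\mathrm{Sym}(T^{+*})\otimes\mathrm{Sym}(T^-)\otimes\det T^-\otimes{\textstyle\bigwedge}(T^{+*}\oplus T^{-*}).\]
Its invariants have dimension one. This gives the bound.

\textbf{(3)}. At a general point of a component of $\Spec A_{\bi'}$ the flag is a shuffle, and $X$ separates the segments. The two letters stand in increasing order, so they belong to different segments and $z\ne0$. At a point of $\Spec A_\bi$ with $z\neq0$, the relation $[X,N]=0$ kills the entry of $N$ joining the two letters, so the point lies in $\Spec A_{\bi'}$. Hence $zI=0$.

We have $\mathbb DA_{\bi'}=\Hom_{A_\bi}(A_{\bi'},\mathbb DA_\bi)$ and $\dim Y_{\bi'}=\dim Y_\bi-1$. By \eqref{dual}, $\mathrm{Ann}(I)$ is free over $A_{\bi'}$ on an $H$-invariant element of degree one. The invariants of degree zero in $A_{\bi'}$ are the constants. So this generator is proportional to $z$.
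\end{proof}

\section{Self-duality}\label{s4}

\begin{prop}\label{selfdual}
For every closed point $x$ we have $\widehat\cW_x\simeq\Hom_{\widehat R_x}(\widehat\cW_x,\widehat R_x)$.
\end{prop}
\begin{proof}
We use the notation of \cite[\S2]{CEG}. Let $S_N$ be the space of algebraic automorphic forms of level $U_1(Q_N)$, with coefficients $(\sigma_{min}^\circ)^d$ at $\p$, localized at $\mathfrak m_{Q_N}$ and cut out by the projector $\mathrm{pr}$. We first find Hecke-linear maps between $S_N$ and $S_N^d$ whose two composites equal $p^c$, with $c$ independent of $N$.

Summation over double cosets is a perfect pairing between forms with dual coefficients, and $[UgU]$ is adjoint to $[Ug^{-1}U]$. The group $\widetilde G$ is the unitary group of a hermitian space. Conjugating the coordinates in an orthogonal basis gives an automorphism of $\widetilde G$. At inert places it preserves the conjugacy class of each hyperspecial subgroup, and at split places it is $g\mapsto{}^tg^{-1}$ up to conjugation. Twist the pairing by this automorphism and by a suitable right translation. Then $[UgU]$ is adjoint to $[Ug^*U]$, where:
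\begin{itemize}
\item $g^*={}^tg$ at split places of maximal level;
\item $g^*=\delta\,{}^tg\,\delta^{-1}$ at $v\in Q_N$, where $\delta$ is the block matrix $\mathrm{diag}(1,\varpi_v)$ adapted to the two-block parahoric;
\item $g^*=w_0\,{}^tg\,w_0$ at the auxiliary place $v_1$.
\end{itemize}
These anti-involutions preserve the level, and the first two fix the diagonal matrices. So the unramified Hecke operators, the diamond operators and $\mathrm{pr}$ are self-adjoint.

At $v_1$ the residual Frobenius eigenvalues are distinct, and no ratio of two of them is the norm of $v_1$. The Iwahori--Hecke algebra completed at this central character is therefore a matrix algebra over its centre, which $*$ fixes. The localization at $v_1$ is given by a primitive idempotent, and this is conjugate to its adjoint.

At a place above $p$ the twisted pairing replaces the type $\sigma$ by $\sigma'(g)=\sigma^\vee({}^tg^{-1})$. The algebraic part is unchanged. By the theorem of Gelfand and Kazhdan, the smooth parts have the same multiplicity in every irreducible representation. Their compact inductions are projective, so they are isomorphic after completion at any maximal ideal of the Bernstein centre. The homomorphisms between them thus form an invertible module over the centre, which is factorial. Hence $\cI\sigma\simeq\cI\sigma'$. This isomorphism and its inverse have denominators independent of $N$. We have found the required maps.

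The global deformation ring acts through the Hecke algebra, and we have $\Hom_\cO(-,\cO)\simeq\Hom_{\cO[\Delta_{Q_N}]}(-,\cO[\Delta_{Q_N}])$. For each open ideal $\mathfrak b\subset S_\infty$, the module $M_\infty(\sigma^\circ_{min})/\mathfrak b$ is by construction the reduction of some $S_N^d$ with framing variables added. So there are $R_\infty$-linear maps between it and its $S_\infty/\mathfrak b$-dual with both composites $p^c$. Such pairs form an inverse system of non-empty finite sets. An element of the limit identifies $\cW$ with its $S_\infty[1/p]$-dual. Since $\widehat R_x$ is Gorenstein, local duality finishes the proof.
\end{proof}

\section{Local-Global compatibility in varying weight}\label{s5}

Let $\Fil_\bullet$ be a flag of Weil--Deligne subrepresentations of $\omega$ of type $\bi$, with graded pieces $\omega_j=\eta_{i_j}$ of dimension $n_j$. Let $R'$ be the $\widehat R_x$-algebra which classifies deformations together with a stable flag lifting $\Fil_\bullet$. Consider the following conditions.
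\begin{itemize}
\item[(G1)] $\Hom_{WD}(\omega_j,\omega/\Fil_{j-1})$ has dimension one for all $j$, or the same holds for the dual flag in $\omega^\vee$.
\item[(G2)] For every $\kappa$ the Hodge flag is opposite to $\Fil_\bullet$. It then splits $\Fil_\bullet$, with projectors $e_{\kappa,1},\dots,e_{\kappa,k}$.
\item[(G3)] No non-zero morphism $\ell:\End_{\Fil}(\omega)\to|\cdot|$ of Weil--Deligne representations kills all the $e_{\kappa,j}$.
\end{itemize}

\begin{prop}\label{free}
Under (G1)--(G3), $\sM_\bi$ is a free $R'$-module.
\end{prop}

\begin{proof}
\textbf{Step 1. The eigenvariety.} We follow \cite{Loe,BD}. Write $\rho_\bi$ as a compact induction from the normalizer $\widetilde J$ of $(J_M,\lambda_M)$, so that $\Lambda=E[\widetilde J/J_M]$. Let $(J,\lambda)$ be a cover of this type \cite{BK2}. The elements of $\widetilde J$ which contract the unipotent radical of $P$ strongly enough form a semigroup $\Sigma$ which generates $\widetilde J$. By \cite[\S7]{BK1} we have $P_\bi\simeq\cI_J^G\lambda$, and $m\in\Sigma$ acts by a Hecke operator $U_m$ supported on $JmJ$.

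View characters of $(F^\times)^k$ as characters of $M$. Let $\mathcal U$ be a small polydisc around $1$ in the $dk$-dimensional space of characters of $(\cO_F^\times)^k$, and extend the universal character by $\varpi\mapsto1$. For an $M$-dominant weight $\mu$, twist the algebraic representation of $M$ of highest weight $\mu$ by this character and induce it from $\overline P$. Let $\mathcal A_\mu$ be the Banach $\cO(\mathcal U)$-module of sections over $\overline PJ$ which are analytic on the cosets of a fixed small congruence subgroup. Translation by $m^{-1}$ is a compact operator on $\mathcal A_\mu$ for $m\in\Sigma$.

Let $\mathfrak S$ be a small polydisc around the image of $x$ in the generic fibre of $S_\infty$. Put
\[\mathcal C_\mu=M_\infty\otimes_{S_\infty[[J]]}(\cO(\mathfrak S)\widehat\otimes\mathcal A_\mu\otimes\lambda).\]
By (P1) this is a summand of an orthonormalizable $\cO(\mathfrak S\times\mathcal U)$-module. The operators $U_m$ act compactly on it and commute with $R_\infty$. If $\mu$ is dominant, the parabolic BGG resolution gives a sequence
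\begin{equation}\label{bgg}
0\to\cM_\mu(P_\bi)\otimes_{S_\infty}\cO(\mathfrak S)\to\mathcal C_\mu|_1\to\bigoplus_s\mathcal C_{s\cdot\mu}|_1
\end{equation}
which is exact on finite slope parts. Here $\cM_\mu$ is the functor $\cM$ in weight $\mu$, and $s$ runs through the simple reflections of $\mathrm{Res}_{F/\Q_p}GL_n$ outside $M$.

Let $y=(x,\rho_\bi,1)$, and suppose that this system of eigenvalues occurs in $\mathcal C_\mu$. After shrinking $\mathfrak S\times\mathcal U$, Riesz theory gives a finite projective summand $\mathcal N$ of $\mathcal C_\mu$, on which $R_\infty$, $\Lambda$ and $\cO(\mathfrak S\times\mathcal U)$ generate an affinoid algebra $\T$. The space $\Sp\T$ is an arbitrarily small neighbourhood of $y$ in the eigenvariety. The weight and the action of $\Lambda$ combine to characters $\delta_j:F^\times\to\T^\times$ which are trivial at $y$.

\textbf{Step 2. Classical points.} Consider the algebraic characters $\nu=(\nu_j)$ of $(F^\times)^k$ which lie in $\mathcal U$ and have all gaps $\nu_{\kappa,j}-\nu_{\kappa,j+1}$ large. They are Zariski dense in $\mathcal U$. Up to rescaling the $U_m$, we have $\mathcal C_\mu|_\nu=\mathcal C_{\mu+\nu}|_1$. For central $m\in\Sigma$, the operator $\mu'(m)U_m$ on $\mathcal C_{\mu'}|_1$ is bounded for the supremum norm, independently of $\mu'$. So the last term of \eqref{bgg} in weight $\mu+\nu$ has only large slopes, and $\mathcal N|_\nu$ lies in the first term.

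At a point above $\nu$ we have $\delta_j=\nu_ju_j$ with $u_j$ unramified and $\delta_j(\varpi)$ a unit. The slopes of the $\omega_j\otimes u_j$ thus increase with large gaps, so these representations are distinct and unlinked. At such a point $\Lambda$ is \'etale over $\fZ$, and $P_\bi$ has the same completion as $\cI_K^G\sigma_{max}(\lambda)$. By (P2), the completions of $\mathcal N|_\nu$ are free over regular rings through which $\T$ acts. So an element of $\T$ which vanishes at all the points above $\nu$ kills $\mathcal N|_\nu$. It follows that $\T$ is reduced and that these \emph{classical} points are dense.

At a classical point the Galois representation is potentially crystalline of weight $\mu+\nu$, with Weil representation $\bigoplus\omega_j\otimes u_j$. The Newton number of the sum of the first $j$ terms differs by a bounded amount from the smallest possible Hodge number. Any other Hodge number exceeds the smallest by one of the large gaps. By weak admissibility the Hodge flags are opposite to this flag.

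Let $D$ be the $(\varphi,\Gamma)$-module of the Galois representation over $\T$. By \cite{Ber}, at a classical point $D$ has a filtration such that $\gr_j(\delta_j^{-1})$ is de Rham with Weil representation $\omega_j$. Its weights are $h_{\kappa,l}=-\mu_{\kappa,l}+l-1$, for $l$ in the $j$-th block. At $y$ the flag $\Fil_\bullet$ gives a filtration of the same kind, with weights $i_{\kappa,l}$ by (G2).

\textbf{Step 3. Interpolation of the filtration.} Let $\mu$ be $\xi$ or some $s\cdot\xi$. We assume the first alternative in (G1); for the second, argue with $D^\vee$. Let $\mathcal D_j$ be the de Rham $(\varphi,\Gamma)$-module with Weil representation $\omega_j$ and all weights zero, and let $L$ be a large integer. Suppose that $\Fil_{j-1}D$ has been constructed near $y$, compatibly with the filtrations at $y$ and at the classical points. Put $D'=D/\Fil_{j-1}D$.

The cohomology of $\mathcal Hom(t^L\mathcal D_j(\delta_j),D')$ is a perfect complex in degrees $[0,2]$ which commutes with base change \cite[\S4.4]{KPX}. Its $h^0$ equals one at $y$, by (G1), and it is non-zero at the classical points. In a representative which is minimal at $y$, the term of degree $0$ has rank one. The first differential vanishes on a dense set, so it is zero. We obtain a map $f:t^L\mathcal D_j(\delta_j)\to D'$ which is non-zero at all points near $y$.

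Write $t=\prod t_\kappa$, and put $\theta=\prod t_\kappa^{a_\kappa}$ with $a_\kappa=\sum_l(L+h_{\kappa,l})$, summed over the $j$-th block. At classical points $\bigwedge^{n_j}f$ is divisible by $\theta$. Divisibility is tested by the vanishing of an element of a finite projective $\T$-module, so it holds over $\T$. At $y$ the exact power of $t_\kappa$ dividing $\bigwedge^{n_j}f$ is $\sum_l(L+i_{\kappa,l})$. Hence
\begin{equation}\label{ineq}
\textstyle\sum_lh_{\kappa,l}\le\sum_li_{\kappa,l}\quad\text{for all }\kappa.
\end{equation}
If equality holds, then $\theta^{-1}\bigwedge^{n_j}f$ is saturated at $y$, hence near $y$. It satisfies the Pl\"ucker relations, so it defines a saturated submodule $\gr_jD\subset D'$. We have $\det\gr_jD=(\det\gr_jD_y)(\delta_j^{n_j})$, and $f[1/t]$ is an isomorphism onto $\gr_jD[1/t]$. The induction then continues.

For $\mu=\xi$ equality always holds, and we get a filtration of $D$. For $\mu=s\cdot\xi$, the $h_{\kappa,l}$ are the $i_{\kappa,l}$ with two weights exchanged across the boundary of two blocks. Then \eqref{ineq} fails for the first of these blocks. So $y$ does not occur in any $\mathcal C_{s\cdot\xi}$.

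From now on $\mu=\xi$. If $y$ does not occur in $\mathcal C_\xi$ then $\sM_\bi=0$. Otherwise \eqref{bgg} shows that $\sM_\bi$ is the fibre of $\widehat{\mathcal N}_y$ over $1\in\mathcal U$. The module $\widehat{\mathcal N}_y$ is maximal Cohen--Macaulay over $\widehat\T_y$, which has dimension $e+dk$.

\textbf{Step 4. Smoothness.} Given a deformation of $x:R_\infty\to E$ and of the filtration on $D_y$, define characters $\delta_j\equiv1$ by $\det\gr_j=(\det\gr_jD_y)(\delta_j^{n_j})$. Let $R^{par}$ pro-represent the deformations for which every $\gr_j(\delta_j^{-1})$ is de Rham. Step 3 gives a surjection $R^{par}\to\widehat\T_y$. We bound the tangent space of $R^{par}$.

Let $\mathcal P=\End_{\Fil}(D_y)$. Let $\mathcal P'$ be the kernel of the map from $\mathcal P$ to $\bigoplus_j(\mathrm{ad}^0\gr_jD_y)/t^L$. A tangent vector gives a class in $H^1(\mathcal P)$. This class dies in $H^1(\mathcal P/\mathcal P')$, because a de Rham extension splits over $B^+_{dR}$. So it comes from $H^1(\mathcal P')$. By (P1) the tangent vectors with trivial class form a space of dimension $e-dn(n-1)/2-h^0(\mathcal P)$. As the weights are regular,
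\[h^0(\mathcal P/\mathcal P')=d\sum_j\Big(\frac{n_j(n_j+1)}2-1\Big)=d\Big(\operatorname{rk}\mathcal P-\frac{n(n-1)}2-k\Big).\]
The image of $H^1(\mathcal P')$ in $H^1(\mathcal P)$ has dimension $h^1(\mathcal P')-h^0(\mathcal P')+h^0(\mathcal P)-h^0(\mathcal P/\mathcal P')$. By the Euler characteristic formula \cite{Liu}, the tangent space therefore has dimension at most $e+dk+h^2(\mathcal P')$.

By duality \cite{Liu}, $H^2(\mathcal P')$ is dual to $\Hom(\mathcal P',D_{rig}(\varepsilon))$. Such a map induces a morphism $\ell$ as in (G3) which kills $\Fil^0D_{dR}(\mathcal P')$. The projectors $e_{\kappa,j}$ lie in this space, since they preserve both flags and are scalar on each graded piece. So $h^2(\mathcal P')=0$.

Thus $R^{par}=\widehat\T_y$ is regular, and $\widehat{\mathcal N}_y$ is free over it. The fibre of $R^{par}$ over $1\in\mathcal U$ classifies the deformations with de Rham graded pieces. By (G2) the weights increase along the filtration, so these deformations are de Rham. By \cite{Ber} their filtrations correspond to stable flags in the Weil--Deligne representation. So this fibre is $R'$.
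\end{proof}

\section{Support of patched modules}\label{s6}

\begin{thm}\label{locfree}
The module $\cW$ is locally free of rank at most one over $R$. In particular its support is open and closed.
\end{thm}

\begin{proof}
By (P4) the generic ranks are at most one. Suppose that $\q$ is minimal among the primes where $\cW$ is not free. By (P2), $R_\q$ is not regular. Let $x$ be a general closed point of $V(\q)$. By Lemma \ref{model} it has a linked pair of segments.

\emph{Reduction.} Suppose that $\q$ has height at least two. Let $B$ be the localization of $R^+$ at a minimal prime of $\q R^+$. Its punctured spectrum is connected, and $\cW$ is a line bundle on it. By Proposition \ref{selfdual} the square of this line bundle is trivial. The bundle itself is not trivial, since $\cW\otimes B$ has depth at least two and is not free.

If $\dim B\ge3$ this is impossible, since $\mu_2$-torsors extend over the closed point of a complete intersection of dimension at least three \cite[X, Th\'eor\`eme 3.4]{SGA}. It is also impossible if $\dim B=2$ and $x$ has only one linked pair. Indeed $\Spec B$ then consists of two regular surfaces crossing along a regular curve, and by Mayer--Vietoris the Picard group of its punctured spectrum is $\Z$. So either $\q$ has height one, or it has height two and $x$ has at least two linked pairs.

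Call \emph{clusters} the maximal intervals in the support of $U$. Let $c$ be the number of segments minus the number of clusters. The configuration of segments, up to moving the clusters, defines a finite constructible partition of $\Spec R$. In the local model, the part containing $x$ is given by the conditions that $N$ stays in its orbit and that $X$ has one eigenvalue on each cluster. This locus is irreducible of codimension $c$. So $c\le\operatorname{ht}\q$, and in the two remaining cases equality holds. By Lemma \ref{model}(2), we may therefore take $X$ to be a general nilpotent element of $\End(U,N)$, and the Hodge flags to be general.

\emph{What has to be found.} We look for a stable flag satisfying (G1), such that $R'$ is finite free over $\widehat R_x$, and such that $m_\bi(\pi_0)\ne0$ for the generic constituent $\pi_0$ of $\pi_{gen}(r_x)$. Condition (G2) holds for general Hodge flags. If (G3) holds too, then $\sM_\bi$ is free over $\widehat R_x$ by Proposition \ref{free}. The completion of $\cI_K^G\sigma_{min}(\lambda)$ is the projective cover of $\pi_0$, so $\widehat\cW_x$ is a summand of $\sM_\bi$. It is then free, a contradiction.

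To check (G3), let $\mathfrak b\subset\g_0$ and $\mathfrak n\subset\g_1$ be the stabilizers of the flag. A morphism $\ell$ is the same as a linear form on $\mathfrak n$ killing $[X,\mathfrak n]+[N,\mathfrak b]$. Each $\psi\in\g_{-1}$ defines a nilpotent operator on the space of $\omega$. The number $\tr(\psi(e_{\kappa,1}+\dots+e_{\kappa,j}))$ is zero if $\psi$ preserves $\Fil_j$. Otherwise it is non-zero for a general Hodge flag. So by triangularity, (G3) follows from:
\begin{itemize}
\item[$(\dagger)$] There are $\psi_1,\dots,\psi_h\in\g_{-1}$ such that every $\ell$ is a combination of the forms $\tr(\psi_l\,\cdot)$, and such that for each $l$ some step of the flag is preserved by $\psi_1,\dots,\psi_{l-1}$ but not by $\psi_l$.
\end{itemize}

\emph{Case 1: the segments can be ordered so that both end points increase weakly.} Map each segment to the previous one by the identity on their overlap. This endomorphism is regular nilpotent on every $U_a$, so the same holds for $X$. Take the unique stable flag of type $\bi_0$. Then (G1) holds, $m_{\bi_0}(\pi_0)\neq0$, and $R'=\widehat R_x\otimes_{\widehat\fZ}\widehat\Lambda$.

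Here $\mathfrak n=\g_1$, so each $\ell$ is given by some $\psi$ commuting with $X$. Such elements have a basis $\psi_{a,l}:U_{a+1}\to U_a$, where $\psi_{a,l}$ has image $\ker(X^l|U_a)$. The step $U_{>a}\oplus\ker(X^{l-1}|U_a)$ is not preserved by $\psi_{a,l}$. It is preserved by $\psi_{a',l'}$ if $a'>a$, or if $a'=a$ and $l'<l$. This gives $(\dagger)$.

\emph{Case 2: some segment lies strictly inside another at both ends.} Then $c=2$. One cluster consists of these two segments and a third, linked to both. The other clusters are single segments. They contribute no $\ell$ and can be placed anywhere in the ordering, so we ignore them. Up to duality the three segments are $\Delta=[a,b]$, $\Delta'=[a',b']$, $\Delta''=[a'',b'']$, with
\[a<a'<a''\le b'+1,\qquad b'<b<b''.\]
Build a flag from the top by removing simple quotients in the order
\[a'',\dots,b';\qquad a',\dots,b;\qquad a,\dots,b''.\]
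At each stage exactly one of the remaining segments begins at the letter to be removed. So (G1) holds for the dual flag, and the fibre of $Y_\bi\to\g_1$ at $N$ is a reduced point. The three displayed intervals (the first may be empty) are nested, so they are the segments of $\pi_0$. Hence $m_\bi(\pi_0)\ne0$ and $Y_\bi\to\g_1$ is surjective. This map is therefore an isomorphism near $N$, and $R'=\widehat R_x$.

It follows that $\mathfrak n/[N,\mathfrak b]=\g_1/[N,\g_0]$, so each $\ell$ is given by some $\psi$ commuting with $N$. These have a basis $\psi_1:\Delta''\to\Delta'$, $\psi_2:\Delta''\to\Delta$. The step $\Delta\oplus\Delta''_{>b'}$ is not preserved by $\psi_1$. The step $\Delta''_{>b}$ is killed by $\psi_1$ and not preserved by $\psi_2$. This gives $(\dagger)$.
\end{proof}

\section{Computation of locally algebraic vectors}\label{s7}

Let $x$ be a closed point in the support of $\cW$. A superscript $+$ denotes base change to $R^+$, from $\widehat R_x$ or from $E[\cL]$. The map $E[\cL]\to R^+$ is regular, so the rings $A^+=R^+\otimes_{\widehat\fZ}\widehat\Lambda$ and $A^+_\bi$ are reduced and Theorem \ref{springer} applies to them.

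\begin{prop}\label{ihara}
For every ordering, $\sM_\bi^+\simeq A_\bi^+$. Every irreducible subrepresentation of $\pi_x$ is generic.
\end{prop}
\begin{proof}
Let $x'\in\operatorname{Supp}\cW$ be a closed point with $r_{x'}$ generic. By (P4), \eqref{shuffle} and \eqref{fibre}, a point $(x',\rho')$ lies in the support of $\cM(P_\bi)$ if and only if $\rho'$ is a shuffle of the segments of $x'$. This means that $WD(r_{x'})$ has a stable flag with the parameter of $\rho'$ as graded pieces. Such $x'$ are dense in a neighbourhood of $x$, by Theorem \ref{locfree}. Hence the supports of $\sM_\bi^+$ and $A_\bi^+$ contain the same components of $\Spec A^+$. Both modules are maximal Cohen--Macaulay, so $\sM_\bi^+$ is a faithful $A_\bi^+$-module. It remains to show that it is cyclic.

Over $\widehat\Lambda$, the representation $P_{\bi_0}$ is a quotient of $\cI_K^G\sigma_{min}(\lambda)\otimes_\fZ\widehat\Lambda$, because its fibre has generic cosocle. So $\sM_{\bi_0}^+$ is cyclic by Theorem \ref{locfree}. Suppose that $\sM_\bi^+\simeq A_\bi^+$, and let $\bi\to\bi'$ be a move. We claim that $\alpha:\sM_\bi^+\to\sM_{\bi'}^+$ is surjective. We may assume that the move is linked. For $m\in\sM^+_{\bi'}$ the element $\alpha'(m)$ is killed by $I$. By Theorem \ref{springer}(3) it equals $zw$ for some $w$. Then $zm=\alpha\alpha'(m)=z\alpha(w)$. Since $z$ is not a zero divisor on $\sM^+_{\bi'}$, we get $m=\alpha(w)$. This proves the claim and the first assertion.

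Let $\pi\subset\pi_x$ be irreducible. By (P2) it is a quotient of some $i_{\overline P}(\rho_\bi)$. As $\sM_{\bi_0}\to\sM_\bi$ is surjective, the composite $i_{\overline P}(\rho_{\bi_0})\to i_{\overline P}(\rho_\bi)\to\pi$ is non-zero. So $\pi$ is generic.
\end{proof}

\begin{thm}\label{onsupport}
For every closed point $x$ in the support of $\cW$ we have $V(r_x)^{l.alg}\simeq BS(r_x)$.
\end{thm}
\begin{proof}
Let $\mathcal H=\End_G(\cI_J^G\lambda)$, and let $\epsilon\in\mathcal H$ be the idempotent of $\sigma_{min}(\lambda)$, so that $\epsilon\mathcal H\epsilon=\fZ$. Let $\sM$ be the completion of $\cM(\cI_J^G\lambda)$ at $x$. Its fibre is dual to $\Hom_J(\lambda,\pi_x)$. By Proposition \ref{ihara} and Nakayama's lemma, $\epsilon\sM\simeq\widehat R_x$ generates $\sM$. So $\sM$ is a quotient of $\mathcal H\epsilon\otimes_\fZ\widehat R_x$.

Decompose $(U,N)$ into segments so that $X$ is strictly triangular, and let $X'$ act on them by distinct scalars. The arc $(X+sX',N)$ lifts to a map $\widehat R_x\to B=E[[s]]$. Twisting the segments of $\pi_{gen}(r_x)$ accordingly gives a family $\Pi$ of induced representations over $B$, with irreducible generic fibre. Let $\nabla$ be the $B$-dual of $\Hom_J(\lambda,\Pi)$. Since $\pi_{gen}(r_x)$ has generic socle, $\nabla$ is generated by $\epsilon\nabla\simeq B$.

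Thus $\nabla$ and $\sM\otimes B$ are both quotients of $\mathcal H\epsilon\otimes_\fZ B$. After inverting $s$, this module has a unique simple quotient, namely $\nabla[1/s]$, and $\sM\otimes B[1/s]\ne0$. As $\nabla$ is torsion free, $\sM\otimes B$ surjects onto $\nabla$. Reducing modulo $s$ and dualizing gives an injection $\pi_{gen}(r_x)\hookrightarrow\pi_x$.

Finally \eqref{fibre}, Proposition \ref{ihara}, Theorem \ref{springer}(2) and \eqref{shuffle} give
\[m_\bi(\pi_x)\le s(\bi)=m_\bi(\pi_{gen}(r_x))\]
for all $\bi$. Every constituent of $\pi_x$ has some $m_\bi\neq0$, so the injection is onto.
\end{proof}

\section{Points on automorphic components}\label{s8}

Call a de Rham representation of regular weight \emph{good} if, over some finite extension of $F$, it is semi-stable, residually trivial, and lies on the same connected component of the geometric generic fibre of the semi-stable lifting ring as a crystalline representation with an invariant complete flag.

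Let $A$ now denote a reduced affinoid algebra. A continuous representation over $A$ sends an open subgroup into $1+pM_n(A^\circ)$. So goodness is constant in connected affinoid families of semi-stable representations of fixed weight. Conjugating by a connected affinoid in $GL_n$ shows that it does not depend on the choice of a lattice or a basis.

\begin{prop}\label{good}
Every de Rham representation $r$ of regular weight is good. If $r$ is potentially crystalline, it is potentially diagonalizable.
\end{prop}

\begin{proof}
After restricting and twisting, $r$ is semi-stable with weights $\le0$. Let $D=D_{st}(r)$, with a fixed basis. Let $\cX$ be the Fargues--Fontaine curve for $E$ and $\mathbb C_p^\flat$, and $\cE$ the bundle attached to $(D,\varphi)$ \cite{FF}. Above $\infty$ there is one point $\infty_\sigma$ for each $\sigma:E\hookrightarrow\overline\Q_p$. Let $m_{\sigma,1}<\dots<m_{\sigma,n}$ be the negatives of the weights there. Put $B=B^+_{dR}/t^L$ with $L$ large, and let $\cX_A$ be the product of the adic curve with $\Sp A$.

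\textbf{Step 1. Families.} Given $h_\sigma\in GL_n(B\widehat\otimes_\sigma A)$, let $\cV(h)\subset\cE_A$ be the modification with lattice $h_\sigma\mathrm{diag}(t^{m_{\sigma,j}})$ at $\infty_\sigma$. A \emph{datum} over $A$ is a pair $(N,h)$, where $N$ is a monodromy operator on $(D,\varphi)\otimes A$ and $\cV(h)$ is a trivial bundle.

Triviality is an open condition on $h$. Indeed, let $Q=\bigoplus B^+_{dR}/t^{m_{\sigma,j}}$. The map $\mathrm{ev}_h:H^0(\cE)\widehat\otimes A\to Q\widehat\otimes A$ with kernel $H^0(\cV(h))$ is surjective, because $H^1(\cX_A,\cO)=0$. It has a continuous $A$-linear section $\mathrm s$. For $h'$ near $h$, the operator $1-\mathrm s(\mathrm{ev}_{h'}\mathrm s)^{-1}\mathrm{ev}_{h'}$ moves a basis of $\cV(h)$ to nearby sections of $\cV(h')$. These form a basis, because $\det\cV(h')=\det\cV(h)$ and their determinant is close to a generator.

Let $u=\pm\log[p^\flat]\in B_{st}$ have monodromy $1$. Call a datum \emph{algebraic} if $\exp(-uN)h$ has entries in $\overline\Q_p\otimes A$. This matrix then defines a filtration on $D$ over a finite extension $F'$. The group $G_{F'}$ acts continuously on $H^0(\cE)\widehat\otimes A$ by $\exp(uN)\gamma\exp(-uN)$, and it preserves $H^0(\cV(h))\simeq A^n$. This is a family of semi-stable representations, whose fibres are given by $V_{st}$. Our $r$ arises from an algebraic datum over $E$.

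The field $\overline\Q_p$ is dense in $B$ \cite{Col}, so every datum is a limit of algebraic ones with the same $N$. Two such approximations close to a given datum over $E$ are joined by the algebraic family $(1-s)h+sh'$ over the unit disc. So they are both good or both not, and we call the given datum good accordingly. By approximation, goodness is constant in every connected family of data. Using the family $(sN,h)$ we may assume from now on that $N=0$.

We will use the following remark. The residue fields of closed points of $\cX$ have the same value group and residue field as $\overline E$. So any element $s_0\ne0,1$ of such a field lies in an open disc with centre in $\overline E$ which contains neither $0$ nor $1$. Removing finitely many such discs and their conjugates from the unit disc leaves a connected affinoid containing $0$ and $1$. Applied to $(1-s)h+sh'$, this shows that goodness depends only on the subsheaf $\cV(h)$.

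\textbf{Step 2. Flags.} Put $\mathfrak D_j=\sum_\sigma m_{\sigma,j}\infty_\sigma$ and $l_j=\deg\mathfrak D_j$. A flag of subbundles $\cF_j\subset\cE_A$ with graded pieces $\cO(\mathfrak D_j)$ gives the modification $\sum_j\cF_j(-\mathfrak D_j)$. It is an iterated extension of copies of $\cO$, so it is trivial.

Every trivial $\cV(h)$ over $E$ arises in this way. Indeed a general basis of its sections has matrix $h\,t^mh_-h_+$ at each $\infty_\sigma$, with $h_-$ lower unipotent and $h_+$ upper triangular. Since $t^mh_-t^{-m}$ is integral, we may take for $\cF_j$ the saturation of the first $j$ sections.

\textbf{Step 3. Any two flags are connected.} After enlarging $E$, all the members of both flags are sums of line bundles. Two independent sections of $\cO(1)$ give a morphism $f:\cX\to\mathbb P^1_E$. Write $\cF_j=f^*\mathcal G_j$, with the same identification $\cE=f^*\mathcal G_n$ for both flags.

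There is an inclusion of subbundles $\iota_j:\mathcal G_j\to\mathcal G_{j+1}$. To see this, consider the inclusion $\phi_j:\cF_j=\bigoplus\cO(a_i)\to\cF_{j+1}=\bigoplus\cO(b_i)$, with the degrees in decreasing order. After splitting off common summands, no entry of $\phi_j$ is a non-zero constant. Then $a_i<b_{i+1}$ for all $i$. Otherwise the first $i$ summands would map isomorphically onto the first $i$ summands, which requires a constant entry. We can now take the bidiagonal matrix with entries $T_0^{b_i-a_i}$ and $T_1^{b_{i+1}-a_i}$, where $T_0,T_1$ are the coordinates on $\mathbb P^1$.

Consider the maps $(1-s)\phi_j+sf^*\iota_j$. Their degeneracy locus in the scheme $\cX\times\mathbb A^1$ does not meet $s=0$ or $s=1$. A component which dominates $\cX$ is cut out by a polynomial $1+c_1s+\cdots$ over the function field. A pole of some $c_i$ would give a point of this component with $s=0$, so all $c_i$ lie in $E$. The other components are closed points. By the remark in Step 1 we can avoid all components. So each of the two flags is connected to the pullback of a flag in $\mathcal G_n$ with graded degrees $l_j$.

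On $\mathbb P^1$ the constructions of Step 2 apply with the divisors $l_j\cdot0$. So all such flags in $\mathcal G_n$ occur in a family over the variety of pairs ($h$ with $\cV(h)$ trivial, general basis of $H^0(\cV(h))$). This variety is irreducible, since it is open in a $GL_n$-torsor over an open subset of a group of jets of $GL_n$. Cover its analytification by connected affinoids on which the graded line bundles are constant. We conclude that either all data are good or none is.

\textbf{Step 4. A good datum.} Choose a $\varphi$-stable complete flag in $D$, and let $c_1,\dots,c_n$ be the degrees of the corresponding line bundles. Then $\cE\simeq\bigoplus\cO(c_j)$. As $\cE$ has a flag with graded degrees $l_j$, the vector $(c_j)$ is majorized by $(l_j)$. So it is a rational convex combination $\sum_wa_w\,w(l)$ of its permutations. Enlarge $E$ by a degree $b$ with all $ba_w\in\Z$. Above each $\infty_\sigma$ there are now $b$ points. At $ba_w$ of them let $h$ be the permutation matrix $w$, in a basis adapted to the flag. The graded pieces of $\cV(h)$ have degree zero. So this is an algebraic datum, and its representation is crystalline with an invariant complete flag.

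If $r$ is potentially crystalline, all the families above are crystalline. Crystalline lifting rings have regular generic fibre, so their connected components are irreducible. The last assertion then follows from \cite[Lemma 1.4.3(1)]{BLGGT}.
\end{proof}

\begin{thm}\label{full}
Every irreducible component of $\Spec R$ is automorphic.
\end{thm}
\begin{proof}
Let $\overline\rho$ be the globalization of $\overline r$ over the CM field $\widetilde F$. A component of $\Spec R$ is given by a component $\mathcal C_v$ of the local ring at each $v|p$. For $v\ne\p$ these rings are potentially crystalline, so $\mathcal C_v$ is potentially diagonalizable by Proposition \ref{good}. By Theorem \ref{locfree} it suffices to find an automorphic lift of $\overline\rho$, unramified outside $p$, which lies on every $\mathcal C_v$.

By Proposition \ref{good} there is a finite Galois extension $F'/F$ such that $\mathcal C_\p$ restricts into a connected component $\mathcal C'$ of the semi-stable space which contains a potentially diagonalizable point. By the Grunwald--Wang theorem there is a tower $L^+/\widetilde F^+$ of totally real cyclic extensions of prime degree with one place above $\p$, whose completion is $F'$. We can arrange that $v_1$ splits completely, and that $L=L^+\widetilde F$ is linearly disjoint over $\widetilde F$ from the field cut out by $\overline\rho$ and $\zeta_p$.

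Carry out the construction of \cite[\S2]{CEG} over $L$ at the place above $\p$. At the other places above $p$ use the types and weights of the restrictions of the $\mathcal C_v$. The completions at those places play no role in that construction or in Theorem \ref{locfree}. By \cite[Theorem A.4.1]{BLGG}, any choice of potentially diagonalizable components of regular weight contains an automorphic lift of $\overline\rho|_{G_L}$. So by Theorem \ref{locfree} over $L$, the support contains the product of $\mathcal C'$ with the components containing the restrictions of the other $\mathcal C_v$. Reduce modulo the augmentation ideal of $S_\infty$. We find that the global deformation ring over $L$ with these local conditions is finite over $\cO$, and that its points in characteristic zero are automorphic.

The global deformation ring over $\widetilde F$ with the conditions $\mathcal C_v$ is finite over that ring \cite[Lemma 1.2.3]{BLGGT} and has dimension at least one \cite[Proposition 1.5.1]{BLGGT}. So it has a point in characteristic zero. This lift is automorphic over $L$, hence over $\widetilde F$ by cyclic descent \cite[Lemma 2.2.2]{BLGGT}.
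\end{proof}

Theorem \ref{line} follows from Theorems \ref{locfree} and \ref{full}. Theorem \ref{main} follows from (P3) and Theorems \ref{onsupport} and \ref{full}. For Corollary \ref{norm}, choose a lattice in $r$ with semisimple reduction, so that the patching construction applies \cite[Remark 2.15]{CEG}. The representation $V(r)$ is admissible and unitary by \cite[Proposition 2.13]{CEG}.

\end{document}
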